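\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\sfd}{\mathsf{d}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}

\title{Spanners in $\ell_1$ Below the Girth Bound via Balanced Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether high-dimensional point sets in $\ell_1$ have sparser spanners than arbitrary metrics. The best known trade-off for them has been the general one, stretch $2k-1$ with $O(n^{1+1/k})$ edges. We prove the following for every $n$-point subset of $\ell_1$, in any dimension.
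\begin{enumerate}[label=(\arabic*)]
\item For every fixed $k\ge2$, there is a spanner with stretch $0.865k+1$ and $O(n^{1+1/k}\log^2 n)$ edges. There is also a $3$-spanner with $O(n^{\sqrt2+\eps})$ edges.
\item For every fixed $t>2$, there is a $t$-spanner with polynomially fewer edges than general metrics require. This does not assume the girth conjecture, and it is false for $t\le 2$.
\end{enumerate}
The spanners are found by a deterministic greedy algorithm in polynomial time. The result extends to $\ell_p$ for $1\le p\le 2$, and its exponents are strictly smaller than those suggested by optimal data-dependent hashing. The main step shows that when a graph has no unusually dense subgraph, a constant fraction of its walks move away from their starting point slowly, under any embedding into Euclidean space.
\end{abstract}

\section{Introduction}

A $t$-spanner of a finite metric space $(X,\sfd)$ is a graph $H$ on $X$, with each edge $xy$ given length $\sfd(x,y)$, whose shortest path metric satisfies
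\[
\sfd_H(x,y)\le t\cdot\sfd(x,y)\qquad\text{for all }x,y\in X.
\]
Since the work of \cite{PS89}, the central issue has been how few edges suffice for a given stretch $t$. Every $n$-point metric has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges \cite{ADDJS93}. We call this the \emph{girth bound}. Dense graphs without short cycles show that it is tight for $k=1,2,3,5$, and the Erd\H{o}s girth conjecture \cite{Erd64} would make it tight for every $k$.

Geometry can help even in high dimension. Euclidean point sets have $O(\sqrt k)$-spanners with $\tilde O(n^{1+1/k})$ edges \cite{HIS13}, and there are improvements over the girth bound in $\ell_p$ for every fixed $1<p<\infty$ \cite{FN22,KP25}. No improvement is possible in $\ell_\infty$, which contains every finite metric. This leaves $\ell_1$, and with it Hamming space. Krauthgamer and Petruschka \cite{KP26} single out this case as the least understood: for fixed stretch above $2$, they record no upper bound better than the one for general metrics.

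\begin{question}\label{q:main}
\emph{Do subsets of $\ell_1$ have polynomially sparser spanners than general metric spaces? If so, for which stretches?}
\end{question}

We answer Question~\ref{q:main} in full: they do exactly when the stretch exceeds $2$. For large $k$, the stretch needed for $\tilde O(n^{1+1/k})$ edges drops by a factor of more than $2.3$.

\subsection{Our Results}

The only geometric property we use is the following.

\begin{definition}[Negative Type]
A metric $(X,\sfd)$ has \emph{$p$-negative type} if there is a map $f$ from $X$ to a Euclidean space with $\|f(x)-f(y)\|^2=\sfd(x,y)^p$ for all $x,y\in X$.
\end{definition}

For $1\le p\le2$, every finite subset of $\ell_p$ has $p$-negative type \cite{Sch38}. Throughout the paper, a parameter $\rho\in(0,1)$ determines the numbers
\begin{equation}\label{eq:sigma}
\lambda:=\frac{1-\rho}{1+\rho},\qquad \sigma_s:=1+\lambda+\dots+\lambda^{s-1}\quad(s\ge1).
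\end{equation}

\subsubsection{Spanner Construction and its Limits}

\begin{theorem}\label{thm:main}
Fix $p\in[1,2]$, an integer $k\ge2$, $\rho\in[1/k,1)$ and $\eps\in(0,1]$, and let
\[
t=\sigma_{k-1}^{1/p}+\sigma_k^{1/p}+\eps .
\]
Every $n$-point metric of $p$-negative type has a $t$-spanner with $O(n^{1+\rho}\log^2n)$ edges. If its aspect ratio is $\Delta$, it also has a $2$-hop $t$-spanner with $O(n^{1+\rho}\log n\log(2\Delta))$ edges. Both can be computed from the distance matrix in deterministic polynomial time.
\end{theorem}

If $\lambda$ were $1$, the stretch for $p=1$ would be $2k-1+\eps$. The gain comes from the geometric decay in \eqref{eq:sigma}, which is supplied by the next theorem. We write $e(S)$ for the number of edges with both endpoints in $S$.

\begin{definition}[Balanced Graph]
A graph with $N$ vertices and $m\ge1$ edges is \emph{$\rho$-balanced} if $e(S)\le m\,(|S|/N)^{1+\rho}$ for every vertex set $S$.
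\end{definition}

\begin{theorem}\label{thm:walks}
For $\rho\in(0,1)$, $k\ge2$ and $\eps\in(0,1]$ there are $K\ge1$ and $c>0$ with the following property. Let $G$ be a $\rho$-balanced graph of average degree $D$, and let $f$ map its vertices to a Euclidean space so that every edge has length at most $1$. Then some vertex $u$ is the start of at least $cD^k$ walks $u=x_0,x_1,\dots,x_k$ that visit only vertices of degree at most $KD$ and satisfy, for all $0\le s\le k$,
\[
\|f(x_s)-f(u)\|^2\le
\begin{cases}\sigma_k+\eps&\text{if }s\equiv k \pmod 2,\\ \sigma_{k-1}+\eps&\text{otherwise.}\end{cases}
\]
\end{theorem}

Every $2$-hop $t$-spanner of the Hamming cube with $n$ points has $n^{1+\Omega(1/t)}$ edges \cite{HIS13,KP26}. For two hops in $\ell_1$, then, only the constant in the exponent could have been improved. We do not determine the best constant, and we do not know whether $n^{1+o(1/t)}$ edges suffice with more hops. The constants hidden in Theorem~\ref{thm:main} depend only on $k,\rho,\eps$, but they come from a regularity argument and are very large.

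\subsubsection{Applications}

\begin{corollary}[$\ell_1$ and $\ell_2$ Instantiations]\label{cor:inst}
Fix $k\ge2$ and $\eps>0$.
\begin{enumerate}[label=(\roman*)]
\item Every $n$-point subset of $\ell_1$ has a spanner with $O(n^{1+1/k}\log^2n)$ edges and stretch
\[
k+1-k\Big(\frac{k-1}{k+1}\Big)^{k-1}+\eps .
\]
For small $\eps$ this is less than $(1-e^{-2})k+1<0.865k+1$.
\item Every $n$-point subset of $\ell_1$ has a $3$-spanner with $O(n^{\sqrt2+\eps})$ edges.
\item Every $n$-point subset of $\ell_2$ has a spanner with $O(n^{1+1/k}\log^2n)$ edges and stretch $\sqrt{1.73k+2}$.
\end{enumerate}
\end{corollary}

\begin{table}[ht]
\centering
\begin{tabular}{lcccc}
\toprule
Edges, up to logarithmic factors & $n^{3/2}$ & $n^{4/3}$ & $n^{5/4}$ & $n^{1+1/k}$\\
\midrule
Stretch in general metrics & $3$ & $5$ & $7$ & $2k-1$\\
Stretch in $\ell_1$ (Corollary~\ref{cor:inst}) & $7/3+\eps$ & $13/4+\eps$ & $4.14$ & $0.865k+1$\\
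\bottomrule
\end{tabular}
\caption{The stretch obtained for a given number of edges.}
\end{table}

These bounds fall below the lower bounds that have actually been proved for general metrics, so the answer to Question~\ref{q:main} needs no conjecture.

\begin{corollary}[Separation]\label{cor:sep}
For every $t>2$ there is $\alpha<\frac1{t-1}$ such that every $n$-point subset of $\ell_1$ has a $t$-spanner with $O(n^{1+\alpha})$ edges, whereas some $n$-point metrics require $\Omega(n^{1+1/(t-1)})$ edges. For $t\le2$, some $n$-point subsets of $\ell_1$ require $\Omega(n^2)$ edges.
\end{corollary}

\subsection{Related Work}\label{sec:related}

\paragraph{High-dimensional spanners.}
The closest earlier work is that of Har-Peled, Indyk and Sidiropoulos \cite{HIS13}, who place stars inside the buckets of a locality-sensitive hash function. The constructions of \cite{FN22,KP25} use random partitions in a similar way. Steiner points, which we do not allow, permit subquadratic Euclidean spanners of stretch $1+\eps$ \cite{AZ23}. Krauthgamer and Petruschka \cite{KP26} show that the full Hamming cube has a $3$-hop $O(1)$-spanner of near-linear size. They also show that the edge-by-edge greedy algorithm of \cite{ADDJS93} can be as wasteful in $\ell_1$ as in general metrics. Our algorithm is instead the star-by-star greedy algorithm of Kortsarz and Peleg \cite{KP94}, and our contribution is the bound on its output.

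\paragraph{Hashing.}
For $c$-approximate near neighbor search in $\ell_1$, classical hashing has exponent $1/c$ \cite{IM98}. Data-dependent hashing has exponent $1/(2c-1)$ \cite{AR15}, and this is optimal in that framework \cite{AR16}. A star of radius $c$ gives stretch $2c$, so these exponents suggest spanners of size $n^{1+2/t}$ and $n^{1+1/(t-1)}$. The first is no better than the girth bound for odd $t$. The second is a natural benchmark, although we know of no place where it is worked out. It ties the girth bound at $t=3$. Corollary~\ref{cor:sep} beats it for every $t>2$.

\paragraph{Tools.}
Balanced subgraphs and their near-regularity go back to Erd\H{o}s and Simonovits \cite{ES70}. The Gaussian test in Lemma~\ref{lem:gauss} is the spherical filter of \cite{BDGL16,ALRW17}. Spectral bounds on the displacement of a reversible walk are due to Ball \cite{Bal92}. Linial, Magen and Naor \cite{LMN02} combined them with girth and expansion to prove distortion lower bounds, and \cite{ANNRW18} used spectral gaps to partition normed spaces. Lemma~\ref{lem:decomp} follows the proof of the spectral regularity lemma \cite{Sze11}, and Lemma~\ref{lem:localize} is a conditioning argument in the style of \cite{RT12}.

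\subsection{Technical Overview}

Take $p=1$ and $\rho=1/k$, and consider a set $E$ of pairs at distance about $1$. By the usual analysis of greedy set cover, it is enough to find one star that takes care of $\Omega(|E|/n^{1+\rho})$ pairs per edge.

\paragraph{A First Attempt: Ball Growing.}
Suppose the graph $E$ is $D$-regular on $N$ vertices, and run a random walk from a vertex $u$. Its distribution cannot spread by a factor much larger than $N^{1/k}$ at each of $k$ steps. A step at which it spreads less reveals a subgraph of degree about $D/N^{1/k}$, and a star from $u$ to that subgraph is as efficient as we need. The endpoints of the step may be at distances $k-1$ and $k$ from $u$. This is the argument of \cite{Awe85,PS89}, and it gives stretch $2k-1$.

\paragraph{A Second Attempt: Passing to a Balanced Subgraph.}
Choose a vertex set $S$ maximizing $e(S)/|S|^{1+\rho}$. It induces a $\rho$-balanced graph. Map the points to Euclidean space so that squared distances equal the original distances. Suppose for now that they lie on a sphere and that typical pairs are nearly orthogonal. If adjacent points had correlation above $\lambda$, a random cap would span more edges than balance allows. So the sphere is small, and typical pairs are at distance at most $1/(1-\lambda)=(k+1)/2$. A star from a typical point then gives stretch $k+1$, which is the hashing benchmark.

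\paragraph{The Crux: Growing Balls Inside the Balanced Subgraph.}
The two arguments can be paid for with the same budget. Passing from $n$ vertices to $N$ loses a factor $(n/N)^\rho$, and ball growing loses only the remaining $N^\rho$. Meanwhile, a walk whose steps have correlation $\lambda$ is at expected distance $\sigma_s$ after $s$ steps. Since $\lambda^k\approx e^{-2}$, after $k$ steps it is still closer to its start, by a constant factor, than a typical point is.

Two points need care. First, balance bounds correlations only for \emph{diffuse} vector fields, which have little mass in any one direction. We split off the non-diffuse part of the embedding and keep a bipartite set of edges on each side of which that part is nearly constant. Second, a bound in expectation is not enough. The step at which the walk fails to spread depends on the walk, and it might always occur when the walk is unusually far from $u$. We therefore discard more edges, keeping a constant fraction, until all $k$ distances along the walk are concentrated.

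\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:main} gives the algorithm and derives Theorem~\ref{thm:main} from Theorem~\ref{thm:walks}. Section~\ref{sec:walks} proves Theorem~\ref{thm:walks}, and Section~\ref{sec:apps} proves the corollaries.

\section{Preliminaries}\label{sec:prelim}

\subsection{Spanners and Graphs}

The \emph{aspect ratio} of a metric is its largest distance divided by its smallest nonzero distance. A $t$-spanner is \emph{$2$-hop} if every pair $x,y$ is joined by a path of length at most $t\cdot\sfd(x,y)$ with at most two edges.

\begin{definition}[Serving a Pair]
For a given stretch $t$, a point $u$ \emph{serves} the pair $xy$ if $\sfd(x,u)+\sfd(u,y)\le t\cdot\sfd(x,y)$.
\end{definition}

The \emph{degeneracy} of a graph is the largest minimum degree of any subgraph. If it equals $a$, then repeatedly deleting a vertex of minimum degree finds an induced subgraph of minimum degree $a$, and also an orientation with all out-degrees at most $a$. Walks may repeat vertices and edges.

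\subsection{Vector Fields and Random Walks}

We write $\calH$ for a finite-dimensional Euclidean space. A \emph{field} on a vertex set $V$ is a map $g:V\to\calH$. It is \emph{$B$-bounded} if $\|g(x)\|\le B$ for all $x$.

\begin{definition}[Diffuse Field]
A field $g$ is \emph{$\eta$-diffuse} if $\frac1{|V|}\sum_{x\in V}\ip{g(x)}{v}^2\le\eta$ for every unit vector $v$.
\end{definition}

For a nonempty edge set $F$, the simple random walk on the endpoints of $F$ has stationary distribution $\pi(x)=\deg_F(x)/(2|F|)$. Its averaging operator $P$ acts on fields. It is self-adjoint for the inner product $\ip gh_\pi=\sum_x\pi(x)\ip{g(x)}{h(x)}$, with spectrum in $[-1,1]$. The stationary walk $X_0,X_1,\dots$ is reversible and satisfies
\begin{equation}\label{eq:dirichlet}
\E\|g(X_0)-g(X_s)\|^2=2\ip{g}{(I-P^s)g}_\pi .
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section we assume Theorem~\ref{thm:walks}. We first show that many walks from one vertex force a dense subgraph. This yields an efficient star in every round of Algorithm~\ref{alg:greedy}, and hence the size bound. Throughout, $p,k,\rho,\eps,t$ are as in Theorem~\ref{thm:main}.

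\begin{algorithm}[ht]
\caption{Greedy-Stars}\label{alg:greedy}
\KwIn{a metric $(X,\sfd)$, a set $E$ of pairs of distinct points, a stretch $t$}
$H\gets\emptyset$\;
\While{$E\ne\emptyset$}{
  For each $u\in X$, let $G_u$ be the graph of pairs in $E$ served by $u$\;
  Choose $u$ so that the degeneracy $a$ of $G_u$ is largest\;
  Find $S\subseteq X$ such that $G_u[S]$ has minimum degree $a$\;
  Add to $H$ the edges from $u$ to $S\setminus\{u\}$\;
  Delete the edges of $G_u[S]$ from $E$\;
}
\Return{$H$}
\end{algorithm}

\begin{lemma}\label{lem:degeneracy}
Suppose a graph has at most $N$ vertices and maximum degree at most $M$, where $M>0$. If a vertex $u$ is the start of at least $c_0M^k$ walks of length $k$, where $0<c_0\le1$, then the degeneracy $a$ of the graph satisfies
\[
a\ge \frac{c_0M}{4k}\Big(\frac{c_0}{2N}\Big)^{1/k}.
\]
\end{lemma}

\begin{proof}
Let $p_s(x)$ be $M^{-s}$ times the number of walks of length $s$ from $u$ to $x$, so that $\sum_xp_s(x)\le1$. Give each walk $u=x_0,\dots,x_k$ weight $M^{-k}$. The total weight is at least $c_0$. Put $L=(2N/c_0)^{1/k}\ge1$, and call step $s$ of a walk \emph{slow} if $p_{s-1}(x_{s-1})\le L\,p_s(x_s)$.

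A walk with no slow step ends at a vertex with $p_k(x_k)<L^{-k}$. Such walks have total weight at most $NL^{-k}=c_0/2$.

Orient the edges with out-degrees at most $a$, and fix $s$. The walks whose $s$th step goes from $x$ to $y$ have total weight at most $p_{s-1}(x)/M$. Summing over edges oriented from $x$ to $y$ gives at most $a/M$. If the step is slow, the same weight is at most $L\,p_s(y)/M$, and summing over edges oriented from $y$ to $x$ gives at most $aL/M$. So the walks with a slow $s$th step weigh at most $2aL/M$. Hence $c_0/2\le 2kaL/M$, which is the claim.
\end{proof}

\begin{lemma}\label{lem:star}
Let $(X,\sfd)$ be an $n$-point metric of $p$-negative type, and let $E$ be a nonempty set of pairs whose distances are within a factor $\Lambda$ of one another. Then for some $u\in X$, the graph $G_u$ has degeneracy
\[
\Omega\Big(\frac{|E|}{n^{1+\rho}\log(2\Lambda)}\Big).
\]
\end{lemma}

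\begin{proof}
Let $T=\sigma_{k-1}^{1/p}+\sigma_k^{1/p}\le 2k$ and $\eps'=\eps/(2k+4)$. For some $r$, the set $E'$ of pairs in $E$ with distance in $(r/(1+\eps'),r]$ has size $\Omega(|E|/\log(2\Lambda))$.

In the graph $(X,E')$, choose a nonempty vertex set $V$ maximizing $e(V)/|V|^{1+\rho}$. Let $G$ be the subgraph it induces, with $N$ vertices, $m$ edges and average degree $D=2m/N$. By maximality, $G$ is $\rho$-balanced and
\begin{equation}\label{eq:density}
DN^{-\rho}=\frac{2m}{N^{1+\rho}}\ge\frac{2|E'|}{n^{1+\rho}}.
\end{equation}

Take $f$ with $\|f(x)-f(y)\|^2=(\sfd(x,y)/r)^p$. Apply Theorem~\ref{thm:walks} with error $\eps'$, obtaining $K$, $c$, a vertex $u$ and at least $cD^k$ walks. Let $xy$ be an edge of one of these walks. Its endpoints occur at times of opposite parity, so
\[
\sfd(x,u)+\sfd(u,y)\le r\big((\sigma_{k-1}+\eps')^{1/p}+(\sigma_k+\eps')^{1/p}\big)
\le(1+\eps')(T+2\eps')\,\sfd(x,y)\le t\cdot\sfd(x,y).
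\]
The middle inequality uses $\sigma_{k-1},\sigma_k\ge1$. Thus all these walks lie in a subgraph of $G_u$ with at most $N$ vertices and maximum degree at most $KD$. By Lemma~\ref{lem:degeneracy} with $M=KD$ and $c_0=c/K^k$, its degeneracy is $\Omega(DN^{-1/k})$. Since $1/k\le\rho$, the claim follows from \eqref{eq:density}.
\end{proof}

\begin{lemma}\label{lem:greedy}
Under the hypotheses of Lemma~\ref{lem:star}, Algorithm~\ref{alg:greedy} runs in polynomial time and outputs $O(n^{1+\rho}\log n\log(2\Lambda))$ edges. Each pair $xy\in E$ is joined in the output by a path with at most two edges and length at most $t\cdot\sfd(x,y)$.
\end{lemma}

\begin{proof}
A pair is deleted only when both its endpoints are equal or joined to a point that serves it. Every pair is served by its own endpoints, so each round deletes at least one pair. This gives correctness and the running time.

Suppose a round begins with $q$ pairs and deletes $j$ of them. Then $j\ge a|S|/2$. By Lemma~\ref{lem:star}, the round adds at most
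\[
|S|\le \frac{2j}{a}=O\big(n^{1+\rho}\log(2\Lambda)\big)\cdot\frac jq
\]
edges. Since $j/q\le\sum_{i=q-j+1}^q1/i$, the fractions $j/q$ sum to $O(\log n)$ over all rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Two Hops.} Apply Lemma~\ref{lem:greedy} to the set of all pairs, with $\Lambda=\Delta$.

\textbf{Removing the Aspect Ratio.} We use a standard contraction of short distances. Fix $\kappa\in(0,1/8]$, and put a minimum spanning tree into the spanner. For each power of two $r$ such that some distance lies in $(r/2,r]$, do the following.

Consider the components formed by tree edges of length at most $\kappa r/n$, and choose a representative of each. Every point $x$ is joined to its representative $x'$ by a tree path of length at most $\kappa r$. Let $E_r$ consist of the pairs $x'y'$ with $\sfd(x,y)\in(r/2,r]$. Their distances lie in $[r/4,2r]$. Run Algorithm~\ref{alg:greedy} on $E_r$, in the metric restricted to the $n_r$ endpoints of these pairs, and add its output. There are at most $n^2$ runs.

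\textbf{Size.} Each of the $n_r$ components involved is within distance $r$ of a point outside it. By the cut property, some tree edge of length at most $r$ leaves it, and that edge is longer than $\kappa r/n$. A given tree edge has length in $(\kappa r/n,r]$ for $O(\log n)$ values of $r$. Hence $\sum_rn_r=O(n\log n)$, and Lemma~\ref{lem:greedy} bounds the number of edges by
\[
n+\sum_rO(n_r^{1+\rho}\log n)=O(n^{1+\rho}\log^2n).
\]

\textbf{Stretch.} If $\sfd(x,y)\in(r/2,r]$, the route through $x'$ and $y'$ has length at most
\[
2\kappa r+t\big(\sfd(x,y)+2\kappa r\big)\le\big(t+4\kappa(t+1)\big)\sfd(x,y).
\]
Running the construction with $\eps/2$ in place of $\eps$, and with $\kappa=\eps/(8(2k+2))$, gives the stated stretch.
\end{proof}

\section{Proof of Theorem~\ref{thm:walks}}\label{sec:walks}

In this section $G$ is a $\rho$-balanced graph on a vertex set $V$, with $N$ vertices, $m$ edges and average degree $D=2m/N$. The field $f$ gives every edge length at most $1$. No constant below depends on $G$, on $f$ or on the dimension of $\calH$.

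\subsection{Two consequences of balance}

\begin{lemma}\label{lem:trim}
There are $K,R\ge1$, depending only on $\rho$, for which the following holds after translating $f$. There are a partition $V=V_0\cup V_1$ and a set $F_0$ of at least $m/4$ edges between $V_0$ and $V_1$, such that every endpoint $x$ of $F_0$ has $\deg_G(x)\le KD$ and $\|f(x)\|\le R$.
\end{lemma}

\begin{proof}
We first bound the number of edges touching a nonempty set $U\subsetneq V$. Split $V\setminus U$ into at most $N/|U|$ parts of size at most $|U|$. Each such edge lies inside the union of $U$ and one part. So there are at most
\begin{equation}\label{eq:touch}
\frac N{|U|}\cdot m\Big(\frac{2|U|}N\Big)^{1+\rho}\le4m\Big(\frac{|U|}N\Big)^\rho
\end{equation}
of them.

Next, let $S$ be a set of $aN$ vertices. Balance and the inequality $a^\rho\le1-\rho(1-a)$ show that the number of edges leaving $S$ is at least
\[
m\big(1-a^{1+\rho}-(1-a)^{1+\rho}\big)\ge2\rho\,a(1-a)\,m .
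\]
Thus a uniform edge is cut by $S$ with at least $\rho$ times the probability that two independent uniform vertices $x,x'$ are separated. A finite Euclidean metric is a nonnegative combination of cut metrics, so $\E\|f(x)-f(x')\|\le1/\rho$. We may therefore translate $f$ so that $\E\|f(x)\|\le1/\rho$.

Put $a_0=8^{-1/\rho}$, $K=2/a_0$ and $R=2/(a_0\rho)$. By Markov's inequality, at most $a_0N$ vertices have degree above $KD$ or norm above $R$. By \eqref{eq:touch}, they touch at most $m/2$ edges. Some bipartition cuts at least half of the other edges.
\end{proof}

The next lemma is where the value of $\lambda$ comes from.

\begin{lemma}\label{lem:gauss}
For $B\ge1$ and $\theta\in(0,1]$ there is $\eta=\eta(\rho,B,\theta)>0$ with the following property. If $g$ is a $B$-bounded, $\eta$-diffuse field, then at most $\theta m$ edges $xy$ of $G$ satisfy
\begin{equation}\label{eq:bad}
\ip{g(x)}{g(y)}>\lambda\|g(x)\|\,\|g(y)\|+\theta .
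\end{equation}
\end{lemma}

\begin{proof}
Let $U=\{x:\|g(x)\|>\theta/B\}$, and put $\hat g(x)=g(x)/\|g(x)\|$ for $x\in U$. An edge satisfying \eqref{eq:bad} has both endpoints in $U$, and $\ip{\hat g(x)}{\hat g(y)}>\lambda':=\lambda+\theta/B^2$. We may assume $\lambda'<1$, since otherwise there is no such edge.

For a threshold $\tau$, let $Q$ be the probability that a standard Gaussian is at least $\tau$. Let $\Gamma(r)$ be the probability that two jointly Gaussian standard variables with correlation $r$ are both at least $\tau$. The function $\Gamma$ is continuous and nondecreasing, and $\Gamma(0)=Q^2$. As $\tau\to\infty$,
\[
Q=e^{-(1+o(1))\tau^2/2},\qquad \Gamma(\lambda')\ge e^{-(1+o(1))\tau^2/(1+\lambda')}.
\]
For the second bound, write the pair as $\sqrt{(1+\lambda')/2}\,Z\pm\sqrt{(1-\lambda')/2}\,Z'$ with $Z,Z'$ independent, and require $Z\ge(\tau+1)\sqrt{2/(1+\lambda')}$ and $|Z'|\le1$. Because $\frac1{1+\lambda'}<\frac1{1+\lambda}=\frac{1+\rho}2$, we can fix $\tau$ so that
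\begin{equation}\label{eq:tau}
\theta\,\Gamma(\lambda')>(2Q^2)^{(1+\rho)/2}.
\end{equation}
Now fix $r_0>0$ with $\Gamma(r_0)\le\frac32Q^2$, and put $\eta=\theta^4r_0^2Q^2/(2B^6)$.

Let $\gamma$ be a standard Gaussian vector in $\calH$, and let $S=\{x\in U:\ip\gamma{\hat g(x)}\ge\tau\}$. Diffuseness gives $N^{-2}\sum_{x,x'}\ip{g(x)}{g(x')}^2\le\eta B^2$, and hence
\[
\frac1{N^2}\sum_{x,x'\in U}\ip{\hat g(x)}{\hat g(x')}^2\le\frac{\eta B^6}{\theta^4}=\frac{r_0^2Q^2}2 .
\]
So at most $Q^2N^2/2$ ordered pairs in $U$ have correlation above $r_0$. It follows that $\E(|S|/N)^2\le2Q^2$. By balance and Jensen's inequality,
\[
\E\,e(S)\le m\,\E(|S|/N)^{1+\rho}\le m\,(2Q^2)^{(1+\rho)/2}.
\]
If more than $\theta m$ edges satisfied \eqref{eq:bad}, we would also have $\E\,e(S)\ge\theta m\,\Gamma(\lambda')$. This contradicts \eqref{eq:tau}.
\end{proof}

\subsection{Regularizing the embedding}

Fix $K,R,V_0,V_1,F_0$ as in Lemma~\ref{lem:trim}. We first isolate a diffuse part of $f$. It must be much more diffuse than the fraction of edges we keep, so the lemma allows an arbitrary function $\eta^*$.

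\begin{lemma}\label{lem:decomp}
Let $\xi\in(0,1]$, let $\eta^*:\{0,1,2,\dots\}\to(0,\infty)$, and put $\delta_1(b)=\frac18(1+4R/\xi)^{-2b}$. There are an integer $b$, bounded in terms of $\rho,\xi,\eta^*$, and
\begin{enumerate}[label=(\alph*)]
\item a set $F_1\subseteq F_0$ with $|F_1|\ge\delta_1(b)\,m$,
\item an $R$-bounded, $\eta^*(b)$-diffuse field $w$, and
\item vectors $o_0,o_1$ of norm at most $R$, orthogonal to every value of $w$,
\end{enumerate}
such that $\|f(x)-o_i-w(x)\|\le2\xi$ for every endpoint $x\in V_i$ of $F_1$.
\end{lemma}

\begin{proof}
In this proof, set $f$ to zero outside the endpoints of $F_0$. Let $\nu_1\ge\nu_2\ge\cdots$ be the eigenvalues of $\frac1N\sum_xf(x)f(x)^{\mathsf T}$, padded with zeros. They sum to at most $R^2$, so $\nu_j\le R^2/j$.

Define $b_0=0$ and $b_{l+1}=b_l+\lceil R^2/\eta^*(b_l)\rceil$. For some $l\le16KR^2/\xi^2$, the eigenvalues with index in $(b_l,b_{l+1}]$ sum to at most $\xi^2/(16K)$. Put $b=b_l$. Write $f=z+z'+w$, where the three terms are the projections onto the eigenvectors with index at most $b_l$, in $(b_l,b_{l+1}]$, and above $b_{l+1}$. Then $w$ satisfies (b).

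At most $N/(16K)$ vertices have $\|z'(x)\|>\xi$. They touch at most $DN/16=m/8$ edges of $F_0$, and we discard those edges. The values of $z$ lie in a $b$-dimensional ball of radius $R$. This ball can be split into at most $(1+4R/\xi)^b$ cells of diameter at most $\xi$. Classify the remaining edges by the cells of their endpoints in $V_0$ and $V_1$, and let $F_1$ be the largest class. Finally, let $o_i=z(x)$ for any endpoint $x\in V_i$ of $F_1$.
\end{proof}

To make distances along a walk concentrate, we also need a local version of diffuseness. It comes from the following fact.

\begin{lemma}\label{lem:localize}
For every $\eta>0$ there is $\beta(R,\eta)>0$ with the following property. Let $W$ be a random vector on a finite probability space, with $\|W\|\le R$. Then there is an event $A$ of probability at least $\beta(R,\eta)$ such that $\Var(\ip Wv\mid A)\le\eta$ for every unit vector $v$.
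\end{lemma}

\begin{proof}
Write $\Var W=\E\|W-\E W\|^2\le R^2$. Suppose that $\Var\ip Wv>\eta$ for some unit vector $v$. Split $[-R,R]$ into $L=\lceil2R/\sqrt\eta\rceil$ intervals of length at most $\sqrt\eta$, and condition on the interval containing $\ip Wv$. The variance along $v$ becomes at most $\eta/4$, and the variance orthogonal to $v$ does not increase on average. So the average conditional variance of $W$ is at most $\Var W-3\eta/4$.

Intervals of probability below $\eta/(4R^2L)$ have total probability at most $\eta/(4R^2)$. If every other interval had conditional variance above $\Var W-\eta/2$, the average would exceed
\[
\Big(1-\frac\eta{4R^2}\Big)\Big(\Var W-\frac\eta2\Big)\ge\Var W-\frac{3\eta}4 .
\]
Hence some event of probability at least $\eta/(4R^2L)$ lowers $\Var W$ by at least $\eta/2$. Condition on it and repeat. The process stops after at most $2R^2/\eta$ rounds.
\end{proof}

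For a nonempty edge set $F\subseteq F_0$, a side $i\in\{0,1\}$ and fields $h,h'$, define
\[
\Phi_i(F;h,h')=\frac1{|F|}\sum_{x\in V_i}\ \sup_{\|v\|\le1}\ \sum_{y:\,xy\in F}\ip{h(y)-h'(x)}{v}^2 .
\]
When this is small, $h'(x)$ predicts the value of $h$ at a random neighbor of $x$, in any direction chosen beforehand. Passing to a subset with at least a $\beta$ fraction of the edges of $F$ multiplies $\Phi_i$ by at most $1/\beta$.

\begin{lemma}\label{lem:homog}
For $\xi\in(0,1]$ there is $\beta\in(0,1]$, depending only on $R,k,\xi$, with the following property. For every nonempty $F_1\subseteq F_0$ and every $R$-bounded field $w$, there are a set $F\subseteq F_1$ with $|F|\ge\beta|F_1|$, $R$-bounded fields $h_0=w,h_1,\dots,h_k$, and numbers $c_{i,s}$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\Phi_i(F;h_j,h_{j+1})\le\zeta:=(\xi/(kR))^2$ for $i\in\{0,1\}$ and $0\le j<k$;
\item $|\ip{w(x)}{h_s(x)}-c_{i,s}|\le\xi$ for every endpoint $x\in V_i$ of $F$ and $0\le s\le k$;
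\item every endpoint $x$ of $F$ has $\deg_F(x)\ge|F|/(2N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shrink $F_1$ in $2k+2$ stages, where stage $l$ keeps at least a $\beta_l$ fraction of the current edges. The parameters are chosen backwards. Put $\beta_{2k+2}=1/2$ and $\beta_{2k+1}=\lceil2R^2/\xi\rceil^{-2(k+1)}$. For $l=2k,\dots,1$, put
\[
\eta_l=\zeta\prod_{l'>l}\beta_{l'},\qquad\beta_l=\beta(R,\eta_l).
\]
Let $\beta=\prod_l\beta_l$.

Stage $l=2j+i+1$, for $0\le j<k$ and $i\in\{0,1\}$, defines $h_{j+1}$ on $V_i$. For each $x\in V_i$ with a remaining edge, apply Lemma~\ref{lem:localize} with $\eta_l$ to $h_j(y)$, where $xy$ is a uniform remaining edge at $x$. Keep only the edges in the resulting event, and let $h_{j+1}(x)$ be the mean of $h_j(y)$ over them. On the other vertices of $V_i$, let $h_{j+1}=0$. Each edge has exactly one endpoint in $V_i$, so these choices do not interfere with one another. After the stage, $\Phi_i(\,\cdot\,;h_j,h_{j+1})\le\eta_l$. Later stages raise this to at most $\zeta$, which gives (a).

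In stage $2k+1$, split $[-R^2,R^2]$ into $\lceil 2R^2/\xi\rceil$ intervals of length at most $\xi$. Classify each edge by the intervals containing the $2(k+1)$ numbers $\ip{w(x)}{h_s(x)}$ at its two endpoints. Keeping the largest class gives (b).

In the last stage, let $q$ be the current number of edges. Repeatedly delete a vertex of degree less than $q/(2N)$. This removes fewer than $q/2$ edges and gives (c).
\end{proof}

\subsection{The proof of Theorem~\ref{thm:walks}}

We need one polynomial identity, which turns the bound on one step into a bound on $s$ steps.

\begin{lemma}\label{lem:poly}
For every $s\ge1$ there is a polynomial $r_s$, nonnegative on $[-1,1]$, such that
\[
\sigma_s(1-z)-(1-z^s)=(\lambda-z)\,r_s(z).
\]
\end{lemma}

\begin{proof}
Let $\phi(z)=1+z+\dots+z^{s-1}$. The left side is $(1-z)(\phi(\lambda)-\phi(z))$, which is divisible by $\lambda-z$. The function $\phi$ is nondecreasing on $[0,1]$. On $[-1,0]$ we have $\phi(z)=(1-z^s)/(1-z)\le1\le\phi(\lambda)$. So $(\phi(\lambda)-\phi(z))/(\lambda-z)\ge0$ throughout $[-1,1]$.
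\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
\textbf{Parameters.} Take $K,R$ from Lemma~\ref{lem:trim} and put $\xi=\eps/(108kR^2)$. By the Weierstrass theorem applied to $\sqrt{r_s}$, there are polynomials $q_1,\dots,q_k$ with $|q_s^2-r_s|\le\xi$ on $[-1,1]$. Let $A\ge1$ bound the sum of the absolute values of the coefficients of each $q_s$, and put $B=AR$. Take $\beta$ from Lemma~\ref{lem:homog}. For each integer $b\ge0$, define
\[
\delta(b)=\beta\,\delta_1(b),\qquad
\theta(b)=\frac{\xi\,\delta(b)}{2B^2},\qquad
\eta^*(b)=\frac{\delta(b)}{4KA^2}\cdot\eta\big(\rho,B,\theta(b)\big),
\]
where $\eta(\cdot)$ is the function of Lemma~\ref{lem:gauss}.

Apply Lemma~\ref{lem:decomp} with this $\eta^*$, and then apply Lemma~\ref{lem:homog} to the resulting $F_1$ and $w$. Write $\delta,\theta,\eta^*$ for the values at the integer $b$ obtained. Since $b$ is bounded, $\delta$ is bounded below by a positive constant depending only on $\rho,k,\eps$. We have $|F|\ge\delta m$.

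Let $X_0,\dots,X_k$ be the stationary walk on $F$, with operator $P$. By Lemma~\ref{lem:homog}(c) and the degree bound in Lemma~\ref{lem:trim},
\begin{equation}\label{eq:pi}
\frac1{4N}\le\pi(x)\le\frac K{\delta N}\qquad\text{for every endpoint $x$ of $F$}.
\end{equation}
Put $\tilde f(x)=o_i+w(x)$ for $x\in V_i$, and let
\begin{equation}\label{eq:Y}
Y_s=\|\tilde f(X_0)-\tilde f(X_s)\|^2=\mathbf 1[s\text{ odd}]\,\|o_0-o_1\|^2+\|w(X_0)-w(X_s)\|^2 .
\end{equation}
On the endpoints of $F$, distances under $f$ and $\tilde f$ differ by at most $4\xi$, and they are at most $2R$ and $4R$ respectively. Hence
\begin{equation}\label{eq:approx}
\big|\,Y_s-\|f(X_0)-f(X_s)\|^2\big|\le24R\xi .
\end{equation}

\textbf{Expected Distances.} Fix $1\le s\le k$. Let $g=q_s(P)w$ on the endpoints of $F$, and $g=0$ elsewhere. This field is $B$-bounded. For a unit vector $v$, \eqref{eq:pi} and the bound $\|q_s(P)\|\le A$ give
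\[
\frac1N\sum_x\ip{g(x)}v^2\le4\sum_x\pi(x)\ip{g(x)}v^2\le4A^2\sum_x\pi(x)\ip{w(x)}v^2\le\frac{4KA^2}{\delta}\,\eta^*=\eta(\rho,B,\theta).
\]
So Lemma~\ref{lem:gauss} applies to $g$, and at most a $\theta/\delta$ fraction of the edges of $F$ satisfy \eqref{eq:bad}. Averaging over $F$,
\[
\ip g{Pg}_\pi\le\lambda\,\E\big[\|g(X_0)\|\,\|g(X_1)\|\big]+\theta+\frac{B^2\theta}\delta\le\lambda\ip gg_\pi+\xi .
\]
Since $|(\lambda-z)(r_s(z)-q_s(z)^2)|\le2\xi$ on $[-1,1]$, it follows that
\[
\ip w{(\lambda I-P)\,r_s(P)w}_\pi\ge\ip g{(\lambda I-P)g}_\pi-2R^2\xi\ge-3R^2\xi .
\]
By Lemma~\ref{lem:poly} and \eqref{eq:dirichlet}, this says that
\[
\E\|w(X_0)-w(X_s)\|^2\le\sigma_s\,\E\|w(X_0)-w(X_1)\|^2+6R^2\xi .
\]
Now use \eqref{eq:Y} and $1\le\sigma_s\le k$. Since $Y_1\le1+24R\xi$ by \eqref{eq:approx}, we get
\begin{equation}\label{eq:mean}
\E Y_s\le\sigma_s\,\E Y_1+6R^2\xi\le\sigma_s+30kR^2\xi .
\end{equation}

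\textbf{Choosing a Side.} Each side has stationary probability $1/2$. Let $\mu_{i,s}=\E[Y_s\mid X_0\in V_i]$. For odd $s$, reversing the walk exchanges the sides, so $\mu_{0,s}=\mu_{1,s}=\E Y_s$. For even $s$ we have
\[
\mu_{i,s}=4\ip{w\mathbf 1_{V_i}}{(I-P^s)(w\mathbf 1_{V_i})}_\pi .
\]
This is nondecreasing over even $s$, because the spectrum of $P^2$ lies in $[0,1]$.

For $0\le s\le k$, let $s^*$ be the element of $\{k-1,k\}$ with the same parity as $s$. Choose the side $i$ whose conditional mean is smaller at the even element of $\{k-1,k\}$. Then \eqref{eq:mean} gives
\begin{equation}\label{eq:side}
\mu_{i,s}\le\sigma_{s^*}+30kR^2\xi\qquad\text{for all }1\le s\le k .
\end{equation}

\textbf{Concentration.} For $1\le j\le s\le k$, let
\[
Z_j=\ip{w(X_0)}{h_{s-j}(X_j)-h_{s-j+1}(X_{j-1})}.
\]
Given $X_0,\dots,X_{j-1}$, the vector $w(X_0)$ is fixed and $X_j$ is a uniform neighbor of $X_{j-1}$. Also $X_{j-1}$ has law $\pi$. Lemma~\ref{lem:homog}(a) therefore gives
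\[
\E Z_j^2\le\frac{R^2}2\sum_{i'\in\{0,1\}}\Phi_{i'}(F;h_{s-j},h_{s-j+1})\le R^2\zeta=(\xi/k)^2 .
\]
The sum of the $Z_j$ telescopes, so
\[
\E\,\big|\ip{w(X_0)}{w(X_s)}-\ip{w(X_0)}{h_s(X_0)}\big|\le\xi .
\]
Conditioning on $X_0\in V_i$ at most doubles this. Under that conditioning, Lemma~\ref{lem:homog}(b) says that each of $\|w(X_0)\|^2$, $\|w(X_s)\|^2$ and $\ip{w(X_0)}{h_s(X_0)}$ is within $\xi$ of a constant. Expanding \eqref{eq:Y}, we find that $Y_s$ has conditional mean absolute deviation at most $8\xi$ from a constant. Hence
\[
\E\big[\,|Y_s-\mu_{i,s}|\ \big|\ X_0\in V_i\big]\le16\xi .
\]

By Markov's inequality and a union bound, the conditional probability that $Y_s>\mu_{i,s}+\eps/2$ for some $1\le s\le k$ is at most $32k\xi/\eps\le1/2$. When this does not happen, \eqref{eq:approx} and \eqref{eq:side} give, for every $s$,
\[
\|f(X_s)-f(X_0)\|^2\le\sigma_{s^*}+30kR^2\xi+\frac\eps2+24R\xi\le\sigma_{s^*}+\eps .
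\]

\textbf{Counting Walks.} The stationary walk thus meets the distance bounds of the theorem with probability at least $1/4$. All its vertices have degree at most $KD$ in $G$. By Lemma~\ref{lem:homog}(c) and $|F|\ge\delta DN/2$, each individual walk has probability at most
\[
\frac1{2|F|}\Big(\frac{2N}{|F|}\Big)^{k-1}\le\frac1{\delta DN}\Big(\frac4{\delta D}\Big)^{k-1}.
\]
So at least $N(\delta D/4)^k$ walks meet the bounds, and some vertex $u$ is the start of at least $(\delta/4)^kD^k$ of them.
\end{proof}

\section{Application to $\ell_1$ and $\ell_2$}\label{sec:apps}

\begin{proof}[Proof of Corollary~\ref{cor:inst}]
For (i), take $p=1$ and $\rho=1/k$ in Theorem~\ref{thm:main}. Then $\lambda=\frac{k-1}{k+1}$, and
\[
\sigma_{k-1}+\sigma_k=\frac{2-\lambda^{k-1}(1+\lambda)}{1-\lambda}=k+1-k\lambda^{k-1}.
\]
Moreover $\lambda^{k-1}=(1+\frac2{k-1})^{-(k-1)}>e^{-2}$, so this sum is strictly less than $(1-e^{-2})k+1$.

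For (ii), take $k=3$. Then $\sigma_2+\sigma_3=1+(1+\lambda)^2$ and $1+\lambda=2/(1+\rho)$. The sum is below $3$ whenever $\rho>\sqrt2-1$, and every such $\rho$ exceeds $1/3$. Choose $\rho$ close enough to $\sqrt2-1$.

For (iii), take $p=2$ and $\rho=1/k$. Then $\sqrt{\sigma_{k-1}}+\sqrt{\sigma_k}\le\sqrt{2(\sigma_{k-1}+\sigma_k)}<\sqrt{1.73k+2}$.
\end{proof}

For the separation we use the following graphs of high girth.

\begin{theorem}[\cite{LUW95}]\label{thm:luw}
For every fixed $s\ge2$ and all large $n$, there is an $n$-vertex graph with $\Omega(n^{1+2/(3s-2)})$ edges and no cycle of length at most $2s+1$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:sep}]
\textbf{Upper Bound.} Let $t>2$, and fix an integer $k>t-1$. At $\rho=1/(t-1)$ we have
\[
\sigma_{k-1}+\sigma_k<\frac2{1-\lambda}=\frac{1+\rho}\rho=t .
\]
By continuity, $\sigma_{k-1}+\sigma_k<t$ also holds for some $\rho\in[1/k,1/(t-1))$. Apply Theorem~\ref{thm:main}, and take $\alpha$ strictly between $\rho$ and $1/(t-1)$.

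\textbf{General Metrics.} Choose $s\ge1$ with $2s-1\le t<2s+1$. If $s=1$, let $G$ be a complete bipartite graph with nearly equal sides. Otherwise take $G$ from Theorem~\ref{thm:luw}, and add bridges to make it connected. For $s\ge2$ we have $\frac2{3s-2}\ge\frac1{2s-2}\ge\frac1{t-1}$. So in both cases $G$ has $\Omega(n^{1+1/(t-1)})$ edges and girth at least $2s+2$.

Let $H$ be a $t$-spanner of the shortest path metric of $G$. Discard its edges of length above $t$, and replace each other edge by a shortest path in $G$. The result is a subgraph of $G$ with at most $t|E(H)|$ edges, in which the endpoints of every edge of $G$ are at distance at most $t<2s+1$. By the girth of $G$, this subgraph is all of $G$. Hence $|E(H)|\ge|E(G)|/t$.

\textbf{Stretch at Most Two.} Split $n$ points into two nearly equal classes. Put distance $1$ between classes and $1+\gamma$ within a class. For small $\gamma>0$ this is a perturbation of the regular simplex, so it is Euclidean and therefore embeds isometrically in $\ell_1$. Between points of different classes, every path other than the direct edge has length more than $2$. A $2$-spanner must therefore contain all $\lfloor n^2/4\rfloor$ such edges.
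\end{proof}

\paragraph{AI Disclosure.} The results and the text of this paper were produced by an AI system.

\end{document}
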